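\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{remark}[definition]{Remark}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}\newcommand{\BP}{\mathbb P}\newcommand{\BE}{\mathbb E}
\newcommand{\BT}{\mathbb T}\newcommand{\BG}{\mathbb G}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}\newcommand{\CK}{\mathcal K}
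\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}
\newcommand{\FL}{\mathfrak L}\newcommand{\FM}{\mathfrak M}\newcommand{\FR}{\mathfrak R}
\newcommand{\sL}{\mathsf L}\newcommand{\sM}{\mathsf M}\newcommand{\sY}{\mathsf Y}
\newcommand{\st}{\mathsf t}\newcommand{\se}{\mathsf e}
\newcommand{\bk}{\mathbf k}\newcommand{\bn}{\mathbf n}\newcommand{\bV}{\mathbf V}
\newcommand{\PT}{\mathsf{PT}}\newcommand{\fu}{\mathfrak u}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\fl}{\mathrm{fl}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fix}{\mathrm{fix}}\newcommand{\mov}{\mathrm{mov}}
\newcommand{\RHom}{R\mathcal{H}om_\pi}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\id}{id}
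\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Stable pairs generating series in families]{Rationality and symmetry of stable pairs generating series in families of Fano and Calabi--Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a family of smooth projective 3-folds, descendent invariants of stable pairs are cycle classes. We prove that their generating series are rational and symmetric under $q\leftrightarrow q^{-1}$, modulo rational equivalence, for every family of Fano 3-folds and every family of 3-folds with trivial canonical bundle. The result also covers a mixed case and holds equivariantly. We follow Toda's path of stability conditions, and use a framing functor for his complexes to make every wall simple. At walls involving curves of anticanonical degree zero the obstruction theory is not perfect. We compute their contribution on a blow-up, as a divided difference in the Hodge class.
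\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Pandharipande and Thomas \cite{PT} count curves on a 3-fold by means of stable pairs, that is, pure 1-dimensional sheaves $F$ with a section generating $F$ away from finitely many points. When the 3-fold moves in a family, the resulting numbers become cycle classes on the base. These classes are the subject of this paper.

Let $B$ be a smooth quasi-projective complex variety, and let $\pi\colon\CX\to B$ be a smooth projective morphism with connected fibres of dimension 3. We write $K$ for the relative canonical bundle, $H$ for a $\pi$-ample line bundle and $\CX^r$ for the $r$-th fibre power over $B$. Chow groups have rational coefficients. A class in $H_2(\CX,\BZ)$ is \emph{effective} if it is a sum of classes of curves lying in fibres. We write $\beta'\le\beta$ if $\beta'$ and $\beta-\beta'$ are effective or zero, and we put $d_\beta=-K\cdot\beta$.

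Let $P_{\beta,m}\to B$ be the moduli space of stable pairs on the fibres with $[F]=\beta$ and $\ch_3(F)=m\in d_\beta/2+\BZ$. It has a virtual class of dimension $\dim B+d_\beta$. Let $\BE=[\CO\to\mathbb F]$ be the universal pair, placed in degrees $-1$ and $0$. For $\bk=(k_1,\ldots,k_r)$ the descendent series is
\begin{equation}\label{eq:Z}
Z_\beta(q|\bk)=\sum_m q^m\,p_*\Big(\prod_{i=1}^r\ch_{k_i}(\BE_i)\cap[P_{\beta,m}\times_B\CX^r]^\vir\Big)\in q^{d_\beta/2}A^*(\CX^r)((q)).
\end{equation}
Here $p$ is the projection to $\CX^r$, and $\BE_i$ uses the $i$-th copy of $\CX$. Multiplying by arbitrary cohomology classes $\gamma_1,\ldots,\gamma_r$ of $\CX$ and pushing forward to $B$ gives the usual series with insertion $\prod\ch_{k_i}(\gamma_i)$.

The rationality conjecture for a single 3-fold is discussed in \cite{Pa1}, and its extension to families in \cite[Section 5]{Pa2}. We state it in Chow groups, which implies the cohomological form.

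\begin{conjecture}\label{conj}
The series $Z_\beta(q|\bk)$ is the expansion at $q=0$ of an element of $A^*(\CX^r)\otimes q^{d_\beta/2}\BQ(q)$ which satisfies
\[Z_\beta(q^{-1}|\bk)=(-1)^{k_1+\ldots+k_r}Z_\beta(q|\bk).\]
\end{conjecture}

Most earlier results concern a single 3-fold and are cohomological. The Calabi--Yau case without insertions is due to Toda \cite{To} and Bridgeland \cite{Br}. Pandharipande and Pixton proved rationality for toric 3-folds and for many complete intersections \cite{PP1,PP2}. Call $\beta$ \emph{superpositive} if $d_{\beta'}>0$ for all $0<\beta'\le\beta$. For such classes Karpov and Moreira \cite{KM} proved rationality and symmetry, assuming $h^{p,0}=0$ for $p>0$. Anderson and Joyce \cite{AJ} proved rationality without this assumption and also equivariantly, but not the symmetry. Pardon \cite{Par} treats families with nef anticanonical bundle, in homology and for primary insertions only.

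Our hypothesis allows curves of anticanonical degree zero, provided that $K$ is trivialized along them in a uniform way.

\begin{definition}\label{def:tame}
An effective class $\beta$ is \emph{tame} if there are a line bundle $\kappa$ on $B$ and a morphism $\rho\colon K\to\pi^*\kappa^{-1}$ with the following property. Every irreducible curve $C$ in a fibre with $[C]\le\beta$ either has $K\cdot C<0$ or is disjoint from the zero locus of $\rho$.
\end{definition}

\begin{thm}\label{thm:main}
Conjecture \ref{conj} holds for every tame class $\beta$. Every pole with $q\ne0,\infty$ satisfies $(-q)^{H\cdot\beta'}=1$ for some $0<\beta'\le\beta$.
\end{thm}

Superpositive classes are tame, with $\rho=0$. If $K$ is trivial on the fibres then every effective class is tame, with $\kappa^{-1}$ the Hodge bundle $\pi_*K$. Mixed examples arise when $-K$ is nef and some anticanonical divisor contains no $K$-trivial curve.

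\begin{cor}\label{cor}
Conjecture \ref{conj} holds in the following cases, with no condition on Hodge numbers.
\begin{enumerate}
\item The fibres of $\pi$ are Fano, or more generally $\beta$ is superpositive.
\item The fibres of $\pi$ have trivial canonical bundle.
\item Equivariantly, in $A^*_G(X^r)$, when a linear algebraic group $G$ acts on a polarized 3-fold $X$, trivially on $H_2(X,\BZ)$, and either $\beta$ is superpositive or $K_X$ is trivial.
\end{enumerate}
\end{cor}

When $B$ is a point, (1) contains the main theorem of \cite{KM} and lifts it to rational equivalence. Part (3) gives the equivariant functional equation left open in \cite{AJ}. In a Calabi--Yau family the virtual class has dimension $\dim B$, so (2) concerns classes of positive codimension on $B$ which vanish on every fibre.

\begin{remark}
We do not prove Conjecture \ref{conj} for all families. Tameness fails as soon as a curve of class at most $\beta$ has $K\cdot C>0$. It can also fail when $-K$ is nef, for instance for fibre classes on the product of a K3 surface with $\BP^1$. The hypothesis is used to control the groups $\Ext^3(E,E)$ in Section \ref{sec:virtual}, and we do not know how to remove it.
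\end{remark}

\subsection{Wall-crossing and strategy of proof}
Toda \cite{To} connects stable pairs to their derived duals by a line of stability conditions on complexes. We construct an exact functor from these complexes to vector spaces and decorate each object with a full flag, whose steps are indexed by a set $S$. Generic weights on the steps refine the slope to an invariant $\nu\in\BR^2$, ordered lexicographically. After this refinement only one sheaf splits off at each wall.

Write $\PT$, $\PT^\vee$, $\sL$ and $\sM$ for the collections of descendent classes of stable pairs, dual pairs, flagged semistable complexes and flagged semistable sheaves. They are defined in Sections \ref{sec:bracket} and \ref{sec:wc}, together with a bilinear bracket.

\begin{thm}\label{thm:wc}
Let $\beta$ be tame, and let $x_0=(s_0,0)$ with $s_0$ irrational. Put $c_S=(-1)^{|S|(|S|-1)/2}|S|!$. For all insertions \eqref{eq:Z} we have
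\begin{align*}
c_S\,\PT_{\beta,m}&=\sum_{x_0<\nu_1<\ldots<\nu_k}\big[\sM_{\beta_k,m_k,S_k},\big[\ldots,\big[\sM_{\beta_1,m_1,S_1},\sL^{x_0}_{\beta_0,m_0,S_0}\big]\ldots\big]\big],\\
c_S\,\PT^\vee_{\beta,m}&=\sum_{x_0>\nu_1>\ldots>\nu_k}(-1)^k\big[\sM_{\beta_k,m_k,S_k},\big[\ldots,\big[\sM_{\beta_1,m_1,S_1},\sL^{x_0}_{\beta_0,m_0,S_0}\big]\ldots\big]\big].
\end{align*}
The sums run over $k\ge0$ and decompositions $\beta=\sum\beta_j$, $m=\sum m_j$, $S=\bigsqcup S_j$, and $\nu_j$ is the refined slope of $(\beta_j,m_j,S_j)$. Only finitely many of the $\sL^{x_0}_{\beta_0,m_0,S_0}$ are nonzero, and $\sM_{\beta_j,m_j+tH\cdot\beta_j,S_j}$ is polynomial in $t\in\BZ$.
\end{thm}

The two sums range over opposite cones. Reciprocity for such sums then gives rationality and symmetry at the same time.

\subsection{An example: rigid rational curves}
Suppose the fibres are Calabi--Yau and $\beta$ is represented in each fibre only by a $(-1,-1)$-curve. Then $P_{\beta,m}$ is the projectivization of a bundle of rank $m$ on $B$, say with Chern roots $v_i$. Its obstruction bundle is the relative cotangent bundle twisted by $\kappa$. Put $\lambda=c_1(\kappa)$ and let $z$ be the hyperplane class. The Euler sequence gives, for any polynomial $f$,
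\[\int_{[P_{\beta,m}]^\vir}f(z)=\Res_z f(z)\,\frac{\Psi(0)-\Psi(-\lambda/2)}{\lambda},\qquad \Psi(h)=\prod_{i=1}^m\frac{h+\lambda-z-v_i}{h+z+v_i}.\]
Here $\Psi(-\lambda/2)=(-1)^m$, and $f=1$ gives the familiar $(-1)^{m-1}m$. Virtual localization by itself would compute $\lambda$ times such an integral. This loses information, because $\lambda$ is nilpotent. The main geometric step of the paper shows that the same divided difference governs every simple wall of this kind.

\subsection{Comparison with earlier work}
The path of stability conditions is Toda's, and its use for descendents is due to \cite{KM}. That paper notes the lack of a framing functor and passes through $K$-theory instead. Its restriction to positive classes comes from the need for quasi-smooth stacks.

Flags as a device for simplifying walls come from Mochizuki \cite{Mo} and Joyce \cite{Jo}, and master spaces from Thaddeus \cite{Th}. Adding the cotangent bundle of the flags to the obstructions is a version of the symmetrized pullback of Kuhn, Liu and Thimm \cite{KLT}, who assume that $\kappa$ is a nontrivial equivariant weight. The blow-up in Section \ref{subsec:blowup} is modelled on the intrinsic blow-up of Kiem and Li \cite{KL}; see also \cite{KLS}.

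\section{Reciprocity for sums over shifted cones}

We need only the following elementary case of Stanley's reciprocity \cite{St}. A polynomial with values in a vector space means a finite sum of monomials with vector coefficients.

\begin{lemma}\label{lem:cones}
Let $V$ be a $\BQ$-vector space and $P\colon\BZ^k\to V$ a polynomial. Fix integers $c_j$ and $\ell_j>0$, and put $t_0=0$. The series
\[\sum_{t_j-t_{j-1}\ge c_j}P(t)(-q)^{\sum\ell_jt_j}\qquad\text{and}\qquad(-1)^k\sum_{t_j-t_{j-1}<c_j}P(t)(-q)^{\sum\ell_jt_j}\]
are the expansions at $0$ and at $\infty$ of the same element of $V\otimes\BQ(q)$. Its denominator divides a power of $q\prod_j(1-(-q)^{\ell_j+\ldots+\ell_k})$.
\end{lemma}
\begin{proof}
Put $n_j=t_j-t_{j-1}$ and $y_j=(-q)^{\ell_j+\ldots+\ell_k}$. If $P$ is a monomial in the $n_j$, both series factor over $j$. It remains to note that $\sum_{n\ge c}n^ay^n$ and $-\sum_{n<c}n^ay^n$ both expand $(y\partial_y)^a\big(y^c/(1-y)\big)$.
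\end{proof}

\section{Descendents and the bracket}\label{sec:bracket}

From now on we fix a tame class $\beta$, together with $\kappa$ and $\rho$, and put $\lambda=c_1(\kappa)$. All curve classes are at most $\beta$. There are finitely many of them, and each satisfies $d_{\beta'}\ge0$. A sheaf whose class has $d_{\beta'}=0$ is supported away from the zeros of $\rho$. Statements about $\beta$ below apply equally to each $\beta'\le\beta$.

\subsection{Moments}
A \emph{marking set} is a finite set $S$ which is a disjoint union of at most two totally ordered sets, called its chains. The relation $a<b$ always refers to elements of one chain.

An \emph{$S$-system} $\sY$ consists of an algebraic space $Y$ proper over $B$, a class $[Y]\in A_*(Y)$, a perfect complex $\BE$ on $Y\times_B\CX$, and line bundles $\xi_a$ on $Y$ for $a\in S$. Its \emph{moments} are the classes
\[p_*\Big(\prod_{i=1}^r\ch_{k_i}(\BE_i)\prod_{a\in S}c_1(\xi_a)^{n_a}\cap[Y\times_B\CX^r]\Big)\in A^*(\CX^r).\]
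We identify $\sY$ with the element of $\bV_S=\prod_{r,\bk,\bn}A^*(\CX^r)$ formed by its moments. A function with values in $\bV_S$ is polynomial if each of its coordinates is.

Call a class on $Y\times_B\CX^r$ \emph{tautological} if it is built from the $\ch_k(\BE_i)$, the $c_1(\xi_a)$ and classes on powers of $\CX$, using sums, products, and pullback and pushforward along projections. By inserting diagonals we can give each factor $\ch_k(\BE_i)$ its own copy of $\CX$. The projection formula then shows that the integral of a tautological class is a fixed linear function of finitely many moments.

For two systems we give $Y_1\times_BY_2$ the class $\Delta_B^!([Y_1]\times[Y_2])$. The same argument shows that the integral of a class tautological in both is a fixed bilinear function of their moments. By Grothendieck--Riemann--Roch, the Chern characters of the complexes $\RHom$ between the two universal objects are tautological.

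\subsection{The bracket}
Our complexes have \emph{sheaf type} $(0,0,\beta,m)$ or \emph{pair type} $(-1,0,\beta,m)$. Put $\varepsilon=1$ for a sheaf type with $d_\beta=0$, and $\varepsilon=0$ for all other types. In $K$-theory put
\[T_\fl=\sum_{a<b}\xi_b\xi_a^{-1},\qquad \Omega=\kappa\otimes T_\fl^\vee.\]

Let $S=S_1\sqcup S_2$. Let $\sY_1$ and $\sY_2$ be systems for $S_1$ and $S_2$, with universal objects $\BE^{(1)}$ and $\BE^{(2)}$, the second of sheaf type. The \emph{excess} is $\varepsilon_1+\varepsilon_2-\varepsilon\in\{0,1\}$, where $\varepsilon$ refers to the sum of the two types. Let $\st$ be the standard character of $T=\BG_m$ and put $z=c_1(\st)$. On $Y_1\times_BY_2$ make the substitution
\begin{equation}\label{eq:subst}
\BE=\BE^{(1)}+\BE^{(2)}\otimes\st,\qquad \xi_a\mapsto\xi_a\otimes\st\quad(a\in S_2).
\end{equation}
Let $N=N_+\st+N_-\st^{-1}$ be the moving part of $-\RHom(\BE,\BE)+T_\fl-\Omega$. Define
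\[\Psi(h)=\prod_\pm\sum_{j\ge0}(h\pm z)^{-\rk N_\pm-j}c_j(-N_\pm),\]
expanded in $z^{-1}$. This is the inverse Euler class of $N$ twisted by a line bundle with first Chern class $h$. Put
\begin{equation}\label{eq:kernel}
\mathsf K=\Psi(0)\ \text{ if the excess is }0,\qquad \mathsf K=\frac{\Psi(0)-\Psi(-\lambda/2)}{\lambda}\ \text{ if the excess is }1.
\end{equation}
The division is formal, since the coefficients of $\Psi$ are polynomials in $h$.

\begin{definition}
To obtain a moment of $[\sY_2,\sY_1]\in\bV_S$, apply \eqref{eq:subst} to its integrand, multiply by $\mathsf K$, integrate over $Y_1\times_BY_2$ and take the coefficient of $z^{-1}$.
\end{definition}

\begin{lemma}\label{lem:bilinear}
Fix $S_1,S_2,\beta_1,\beta_2$. If $\sY_1$ has sheaf type, then $[\sY_2,\sY_1]$ is a bilinear function of the moments which does not depend on $m_1$ and $m_2$. If $\sY_1$ has pair type, the same holds for $(-1)^{m_2-d_{\beta_2}/2}[\sY_2,\sY_1]$. Each coordinate involves only finitely many moments.
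\end{lemma}
\begin{proof}
We have $\Psi(h)=(-1)^{\rk N_-}z^{-\rk N}\sum_{j\ge0}\Psi_jz^{-j}$, where $\Psi_j$ is a universal polynomial in $h$ and the $\ch_i(N_\pm)$ with $0\le i\le j$. The integrand is polynomial in $z$, so only finitely many $\Psi_j$ contribute. The flag terms contribute $0$ to $\rk N$ and a constant to $\rk N_-$. The $\RHom$ terms contribute $0$ to both in the first case. In the second case they contribute $d_{\beta_2}$ to $\rk N$ and $d_{\beta_2}/2-m_2$ to $\rk N_-$.
\end{proof}

We use these bilinear maps to define iterated brackets.

\section{Wall-crossing between $\PT$ and $\sL$}\label{sec:wc}

\subsection{Toda's stability condition}
Let $X$ be a geometric fibre of $\pi$, and let $\CA$ be the heart $\langle\Coh_{\le1}(X),\Coh_{\ge2}(X)[1]\rangle$. A \emph{pair complex} is a perfect complex $E$ of Tor-amplitude $[-2,0]$ which is isomorphic to $\CO_X[1]$ outside a closed subset of dimension at most 1. This class is preserved by the duality $\delta E=E^\vee[2]$.

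\begin{lemma}\label{lem:structure}
The following conditions on a complex $E$ are equivalent.
\begin{enumerate}
\item $E$ is a pair complex.
\item $E\in\CA$, the sheaf $\CH^{-1}(E)$ is the ideal of a subscheme of dimension at most $1$, and $\Hom(\CO_x,E)=0$ for all points $x$.
\item There is a triangle $[\CO_X\to F^+]\to E\to F^-$, where the first term is a stable pair and $F^-$ is a pure 1-dimensional sheaf. Either $F^\pm$ may be zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (1) and write $E=[A_{-2}\to A_{-1}\to A_0]$ with locally free terms. The first map is injective. Its cokernel has projective dimension at most 1 and is locally free in codimension 1, so it is torsion free. Hence $\CH^{-1}(E)$ is torsion free and is an ideal sheaf. Finally $\Ext^{<3}(\CO_x,A_i)=0$ gives $\Hom(\CO_x,E)=0$.

Assume (2). Let $F^-$ be the quotient of $\CH^0(E)$ by its 0-dimensional torsion $Q$, and let $E^+$ be the kernel of $E\to F^-$. Since $\Ext^2(Q,\CO_X)=0$, the inclusion $\CH^{-1}(E)\subset\CO_X$ extends to $E^+\to\CO_X[1]$. The fibre of this map is a sheaf $F^+$, which is pure because $\Hom(\CO_x,E)=0$. This gives (3). Lastly (3) implies (1), because pure 1-dimensional sheaves have projective dimension 2.
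\end{proof}

For $s\in\BR$ and a sheaf $F$ of dimension at most 1, put $\theta_s(F)=\ch_3(F)-sH\cdot[F]$ and $\mu(F)=\ch_3(F)/(H\cdot[F])$. A pair complex $E$ is \emph{$s$-semistable} if $\theta_s\le0$ on its subsheaves in $\CA$ and $\theta_s\ge0$ on its quotient sheaves in $\CA$. Equivalently, it receives no nonzero map from a semistable sheaf of slope $>s$ and has no nonzero map to one of slope $<s$. The second form shows that $\delta$ exchanges $s$-semistability with $(-s)$-semistability.

If a subsheaf or quotient sheaf of an $s$-semistable $E$ has slope $s$, then it is semistable, and the complementary quotient or subobject is an $s$-semistable pair complex. This can only happen for $s$ in the discrete set
\[W=\big\{m'/(H\cdot\beta')\colon m'\in\tfrac12\BZ,\ 0<\beta'\le\beta\big\}.\]
For $s\notin W$, semistable pair complexes have only scalar endomorphisms.

Let $\FL^s_{\beta,m}$ be the stack over $B$ of $s$-semistable pair complexes with trivialized determinant. Let $\FM_{\beta,m}$ be the stack of semistable 1-dimensional sheaves. Call a stack \emph{basic} if it has the form $[U/\GL_N]$ with $U$ quasi-affine of finite type. By Simpson's construction \cite{Sim}, $\FM_{\beta,m}$ is basic and has a good moduli space which is projective over $B$. We prove the following analogue in Section \ref{sec:stacks}.

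\begin{theorem}\label{thm:stacks}
\begin{enumerate}
\item The stack $\FL^s_{\beta,m}$ is basic and has a good moduli space which is proper over $B$.
\item For fixed $s$ it is empty for all but finitely many $m$.
\item For fixed $m$ and $s\gg0$ it is $P_{\beta,m}$.
\item Duality gives an isomorphism $\delta\colon\FL^s_{\beta,m}\simeq\FL^{-s}_{\beta,-m}$.
\end{enumerate}
\end{theorem}

\subsection{A framing functor}
Embed $\CX$ in a projective space $\BP^n$, with hyperplane bundle $\CO(1)$. Containing a given curve imposes at least $l+1$ conditions on forms of degree $l$. So a general hypersurface section $D\subset\CX$ of large degree contains no fibre of $\pi$ and no curve of class at most $\beta$ in a fibre. Fix such a $D$.

\begin{lemma}\label{lem:steiner}
Given a bounded family of sheaves $F$ of dimension at most $1$ on the fibres, there is a nonzero vector bundle $\CG$ on $\CX$ with the following properties. On each fibre, $\CG$ and $\CG|_D$ have cohomology only in degree $1$, and $F\otimes\CG$ is $0$-regular for every $F$ in the family.
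\end{lemma}
\begin{proof}
Choose $k$ such that every $F$ is $(k-1)$-regular and $\CO(j)$ has no higher cohomology on the fibres of $\CX$ and $D$ for $j\ge k$. Take general forms $g_1,\ldots,g_a$ of degree $l\gg0$, where $a=Cl$ for a large constant $C$. They have no common zero on $\CX$. Put
\[\CG=\ker\big(\CO(k)^{\oplus a}\to\CO(k+l)\big).\]

We first check that $H^0(F(k-1))^{\oplus a}\to H^0(F(k+l-1))$ is onto. For a nonzero functional $\eta$ on the target, the forms $g$ with $\eta(g\cdot H^0(F(k-1)))=0$ make up a proper subspace, by regularity. Thus each pair $(F,\eta)$ imposes at least $a$ conditions on $(g_i)$. These pairs form a family of dimension $O(l)$, with a constant independent of $C$. Surjectivity follows for large $C$, and it gives $H^1(F\otimes\CG(-1))=0$.

Next let $Y$ be a fibre of $\CX$ or of $D$, and let $0\ne v\in H^0(Y,\CO(k))^{\oplus a}$. As $Y$ is Cohen--Macaulay, a nonzero component of $v$ has support of dimension at least 2. So $\sum g_iv_i=0$ imposes at least $\binom{l+2}2$ conditions on $(g_i)$. The pairs $(Y,v)$ form a family of dimension $O(l)$, hence $H^0(Y,\CG)=0$ for large $l$. The groups $H^{\ge2}(Y,\CG)$ vanish by the choice of $k$.
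\end{proof}

Fix one such $\CG$, for the empty family, and define
\[\Fr(E)=R\Gamma(E\otimes^{L}\CG|_D).\]
This complex lies in degree 0 when $E=\CO_X[1]$. It also does so when $E$ is a pure sheaf, since then $E|_D$ is a 0-dimensional sheaf. By Lemma \ref{lem:structure} it lies in degree 0 for every pair complex. Thus $\Fr$ is exact on sequences of such objects and defines vector bundles on our stacks. The rank of $\Fr$ does not depend on $m$, and it is positive on nonzero sheaves. For sheaves we also put $\Fr_t(F)=\Fr(F\otimes H^t)$.

\subsection{Marked objects}
Let $S$ be a chain with $|S|=\dim\Fr(E)$. A \emph{marking} of $E$ is a full flag in $\Fr(E)$ with steps indexed by $S$. We denote its graded pieces by $\xi_a$. A subobject $E'$ inherits a marking by the set $S(E')$ of steps at which the induced flag jumps, and the quotient is marked by the complement. Sheaves may also be \emph{doubly marked}, with one chain for $\Fr_0$ and one for $\Fr_t$.

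Choose rational weights $\alpha_a$, strictly decreasing along each chain, and put $\alpha(S')=\sum_{a\in S'}\alpha_a$. The \emph{refined slope} of a marked sheaf is
\[\nu(F)=\Big(\mu(F),\ \frac{\alpha(S(F))}{H\cdot[F]}\Big)\in\BR^2.\]
A marked sheaf $F$ is semistable if it is $\mu$-semistable and $\nu(F')\le\nu(F)$ for all subsheaves $F'$ of the same slope. For $x=(s,u)$, a marked pair complex is $x$-semistable if it is $s$-semistable, its subsheaves of slope $s$ have $\nu\le x$, and its quotient sheaves of slope $s$ have $\nu\ge x$.

For sheaves we remove the scalar automorphisms by trivializing $\xi_a$, where $a$ is the first element of $S$. In the doubly marked case we take the first element of the chain for $\Fr_t$.

As for parabolic bundles \cite{MS}, these are the Hilbert--Mumford conditions on the flag bundle over $\FL^s_{\beta,m}$ or $\FM_{\beta,m}$. The relevant relatively ample $\BQ$-line bundle is
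\[\bigotimes_a\xi_a^{-\alpha_a}\otimes\Lambda^{u},\qquad\Lambda=\det R\pi_*\big(\BE\otimes(H-\CO)\big),\]
where for sheaves $u$ is the second coordinate of $\nu(F)$. Indeed $\Lambda$ has weight $H\cdot[F]$ on a summand $F$. We apply geometric invariant theory \'etale locally over the good moduli space \cite{Al,AHR}. It shows that the stacks of semistable marked objects are basic and have good moduli spaces proper over $B$. Their closed points are the direct sums of stable marked objects.

For Theorem \ref{thm:wc} we fix the chain $S$ marking pair complexes of class $\beta$. We choose its weights so that the numbers $\alpha(S')/\ell$, for $\emptyset\ne S'\subset S$ and $1\le\ell\le H\cdot\beta$, are pairwise distinct. Every semistable sheaf marked by a subset of $S$ is then stable, and we write $M_{\beta,m,S'}$ for the moduli spaces.

Call $x$ a \emph{wall} for $S'\subset S$ if $x=(s,\alpha(S_2)/\ell)$ with $s\in W$, $\emptyset\ne S_2\subset S'$ and $1\le\ell\le H\cdot\beta$. Away from the walls we obtain algebraic spaces $L^x_{\beta,m,S'}$, proper over $B$. For $s\notin W$ this space is the flag bundle over $\FL^s_{\beta,m}$. For $s\in W$ and $\pm u\gg0$ it is the flag bundle over $\FL^{s\pm\eta}_{\beta,m}$, with $\eta>0$ small.

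A wall determines $S_2$. So a polystable object on a wall has at most two summands: a stable marked pair complex and a stable sheaf marked by $S_2$. Moreover $x$ is not a wall for $S'\setminus S_2$.

For doubly marked sheaves we vary the weights instead. The walls are the hyperplanes $\alpha(S_1)/\ell_1=\alpha(S_2)/\ell_2$, where $S=S_1\sqcup S_2$ and $\ell_1+\ell_2=H\cdot\beta$. A general segment meets them one at a time. At such a point a polystable object again has at most two summands, marked by $S_1$ and $S_2$, and the weights of $S_i$ lie on no wall for $S_i$. We label them so that $S_1$ contains the element used to remove the scalars. In both settings we speak of a \emph{simple wall}.

\subsection{Virtual classes}
A basic stack $Y$ has a Fulton class $c_F(Y)$. If $Y=[U/\GL_N]$ and $U$ is embedded in a representation $A$, it is the equivariant class $c(T_A-\mathfrak{gl}_N)\cap s(U,A)$; see \cite[Example 4.2.6]{Fu} and \cite{EG}. For $\BT\in K^0(Y)$ we define, following Siebert \cite{Si},
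\[[Y,\BT]=\{c(\BT)^{-1}\cap c_F(Y)\}_{\rk\BT}\in A_{\rk\BT}(Y).\]
On our moduli stacks we take
\begin{equation}\label{eq:T}
\BT=T_B+T_\fl-\Omega+\begin{cases}-\RHom(\BE,\BE)_0&\text{for pair type},\\-\RHom(\BE,\BE)+\CO-\varepsilon\kappa&\text{for sheaf type}.\end{cases}
\end{equation}
This defines the systems $\sL^x_{\beta,m,S}$ and $\sM_{\beta,m,S}$, and their doubly marked analogues. With no marking, $s\gg0$ and $s\ll0$ give systems $\PT_{\beta,m}$ and $\PT^\vee_{\beta,m}$. Siebert's theorem \cite{Si} says that $[Y,\BT]$ is the virtual class of any perfect obstruction theory with virtual tangent bundle $\BT$. So the moments of $\PT_{\beta,m}$ are the coefficients of \eqref{eq:Z}.

We prove the next result in Section \ref{sec:virtual}.

\begin{theorem}\label{thm:simple}
\begin{enumerate}
\item Suppose that one of these moduli spaces $Y$ is the bundle of flags for a chain $S'$ over another one, $Y_0$. Then $[Y]=e(\Omega')\cap\mathrm{pr}^*[Y_0]$, where $\Omega'$ is the part of $\Omega$ belonging to $S'$. In particular $\mathrm{pr}_*[Y]=c_{S'}[Y_0]$.
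\item Let $\sY^\pm$ be the systems on the two sides of a simple wall, where $+$ is the side on which the sheaf marked by $S_2$ may occur as a subobject. Then
\[\sY^+-\sY^-=\sum[\sY_2,\sY_1],\]
summed over the types of the two stable summands on the wall.
\end{enumerate}
\end{theorem}

\subsection{Periodicity}
Tensoring with $H$ does not preserve markings, because it changes $\Fr$. We compare $\Fr_0$ and $\Fr_t$ by a second wall-crossing.

\begin{proposition}\label{prop:periodic}
The function $t\mapsto\sM_{\beta,m+tH\cdot\beta,S}$ on $\BZ$ is polynomial.
\end{proposition}
\begin{proof}
Consider sheaves of type $(\beta,m)$, doubly marked in $\Fr_0$ and $\Fr_t$. We claim that for all weights off the walls the resulting system is polynomial in $t$. We argue by induction on $H\cdot\beta$. The walls do not depend on $t$. By Theorem \ref{thm:simple}(2), Lemma \ref{lem:bilinear} and the induction hypothesis, the jump across each wall is polynomial. It therefore suffices to treat one chamber.

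Take the weights for $\Fr_0$ generic and those for $\Fr_t$ much smaller. The moduli space is then the bundle of flags in $\Fr_t$ over a space which does not depend on $t$. By Theorem \ref{thm:simple}(1), its moments are integrals over that space of fixed polynomials in tautological classes and in the Chern characters of $\Fr_t$. The latter are polynomial in $t$ by Grothendieck--Riemann--Roch. This proves the claim.

Now take the given weights for $\Fr_t$ and much smaller weights for $\Fr_0$. Theorem \ref{thm:simple}(1) shows that the system of sheaves of type $(\beta,m)$ marked only in $\Fr_t$ is polynomial in $t$. The map $F\mapsto F\otimes H^t$ identifies its moduli space with $M_{\beta,m+tH\cdot\beta,S}$. It preserves $\BT$ and the $\xi_a$, and it multiplies $\ch(\BE)$ by $e^{tc_1(H)}$, which is polynomial in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wc}]
By Theorem \ref{thm:simple}(2), for $x$ not on a wall,
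\[\sL^x=\sL^{x_0}+\sum_{x_0<\nu<x}[\sM,\sL^\nu]\quad(x>x_0),\qquad\sL^x=\sL^{x_0}-\sum_{x<\nu<x_0}[\sM,\sL^\nu]\quad(x<x_0).\]
Here $\nu$ is the refined slope of $\sM$, and $\sL^\nu$ has smaller curve class. Iterate these identities and let $x=(s,0)$ with $s\to\pm\infty$. By Theorem \ref{thm:stacks}(2) only finitely many $\sL^{x_0}$ are nonzero, so for fixed $m$ the sums are finite. By Theorem \ref{thm:simple}(1), the moments of $\sL^x$ with $\bn=0$ become $c_S$ times those of $\PT$ or $\PT^\vee$. The last assertion is Proposition \ref{prop:periodic}.
\end{proof}

\section{Moduli stacks of complexes in families}\label{sec:stacks}

In this section we prove Theorem \ref{thm:stacks}. For a single 3-fold, the boundedness and duality statements are due to Toda \cite{To}, and the good moduli spaces to \cite{KM}. Part (4) has already been observed.

\subsection{Boundedness}
The genus of curves of bounded degree in $\BP^n$ is bounded above. So there is $c\ge0$ such that every stable pair of class at most $\beta$ has $\ch_3\ge-c$. Let $E$ be $s$-semistable, with $F^\pm$ as in Lemma \ref{lem:structure}. Pure quotients of $F^+$ are again stable pairs, so all quotients of $F^+$ have $\ch_3\ge-c$. All quotients of $F^-$ have slope at least $s$. Since $\ch_3(F^+)+\ch_3(F^-)=m$, both $F^\pm$ lie in bounded families \cite{Sim}, and hence so does $E$. We also get $m\ge-c-|s|H\cdot\beta$. Together with duality, this proves (2).

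Let $s>\max(0,m+c)$. If $F^-\ne0$ then $s\le\ch_3(F^-)\le m+c$, which is absurd. So $E$ is a stable pair. Conversely, a stable pair has only 0-dimensional quotient sheaves in $\CA$, and its subsheaves have $\ch_3\le m+c$. So it is $s$-semistable. Stable pairs and the associated complexes with fixed determinant have the same deformations \cite[Theorem 2.7]{PT}, \cite{HT}. This proves (3).

Let $\mathfrak P$ be the stack of complexes of Tor-amplitude $[-2,0]$ which are a line bundle in degree $-1$ outside a subset of dimension at most 1. It is open in the algebraic stack of \cite{Li}. Its objects lie in $\CA$, so there are no negative Ext groups between them and $\mathfrak P$ has affine diagonal. The stack of pair complexes with trivialized determinant is affine over $\mathfrak P$.

The semistability condition on quotients says that $\CH^0(E)$ has no quotient of slope $<s$. This is open, by Grothendieck's boundedness lemma and the properness of Quot schemes. The condition on subobjects is its dual. Thus $\FL^s_{\beta,m}$ is algebraic of finite type, with affine diagonal.

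\subsection{The stacks are basic}
Apply Lemma \ref{lem:steiner} to the bounded family of all $F^\pm$, and call the resulting bundle $\CG'$. On $\FL^s_{\beta,m}$ the complex $V=R\pi_*(\BE\otimes\CG')$ is a vector bundle. Let $\CK$ be the fibre of the evaluation map $V\otimes\CG'^\vee\to\BE$. For $F^\pm$ the evaluation map is a surjection of sheaves. For $\CO_X[1]$ its fibre is an extension of vector bundles. Hence $\CK$ is a flat family of sheaves.

Both properties persist on a quasi-compact open $\mathfrak P'\subset\mathfrak P$ containing the image of $\FL^s_{\beta,m}$. Let $\mathfrak T$ be the stack of triples $(\CK,V,\CK\to V\otimes\CG'^\vee)$ whose cone lies in $\mathfrak P'$, with $\CK$ in a large quasi-compact open of the stack of sheaves. It is basic, by the Quot scheme construction. The cone map $\mathfrak T\to\mathfrak P'$ has affine diagonal, and we have just constructed a section of it. Such a section is an affine morphism. Therefore $\mathfrak P'$ is basic, and so is $\FL^s_{\beta,m}$.

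\subsection{Good moduli spaces}
In characteristic zero, a finite type stack with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and $S$-complete \cite[Theorem A]{AHLH}. The stack of coherent sheaves has both properties \cite[Section 7]{AHLH}. We reduce to that case.

Let $R$ be a discrete valuation ring essentially of finite type over $B$. Let $\CY$ be one of the two test stacks $\Theta_R$ and $\mathrm{ST}_R$, and let $E$ be a family of semistable pair complexes over $\CY\setminus0$. We must extend it over $0$. The extension is then unique, because the diagonal is affine.

Outside a closed subset of $\CX_R$ of relative dimension at most 1, the determinant identifies $E$ with $\CO[1]$. Choose $g\in H^0(\CX_R,\CO(l))$ vanishing on this subset but not on the closed fibre. After replacing $g$ by a power, the identification extends to a map $E\to\CO(l)[1]$. On each fibre this map is injective on $\CH^{-1}$. Hence
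\[E=\mathrm{Cone}(\CO(l)\to G)\]
for a flat family $G$ of 2-dimensional sheaves. The family $G$ extends over $\CY$. The map $\CO(l)\to G$ and the trivialization of the determinant extend by Hartogs' theorem. It remains to show that the cone at $0$ is a semistable pair complex.

Consider the abelian category of pairs $V\otimes\CO(l)\to G'$, with $V$ a vector space and $\dim G'\le2$. If $E'$ is the cone of such a pair, put
\[\vartheta=\big(-H^2\ch_1(E'),\ \ch_3(E')-sH\ch_2(E')-(m-sH\cdot\beta)\dim V\big).\]
This is an additive function with values in $\BR^2$, ordered lexicographically, and it vanishes on our pairs. Call a pair with $\vartheta=0$ semistable if all its subpairs have $\vartheta\le0$.

For our pairs this condition says three things. The cokernel $\CH^0(E')$ has dimension at most 1; its quotients have $\theta_s\ge0$; and subsheaves of $G'$ of dimension at most 1 have $\theta_s\le0$. For $\dim F\le1$ we have $\Hom(F,G')=\Hom(F,E')$. By Lemma \ref{lem:structure}, the condition therefore means exactly that $E'$ is an $s$-semistable pair complex.

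The pair at $0$ is the associated graded of a filtration of a semistable pair. So it is semistable once all the graded pieces have $\vartheta=0$. For $\Theta_R$ this holds because it holds over the fraction field. For $\mathrm{ST}_R$ the same graded pieces occur in opposite orders in filtrations of two semistable pairs. Each partial sum of their $\vartheta$ is then both $\le0$ and $\ge0$. This proves that a separated good moduli space exists.

We prove properness by induction on $H\cdot\beta$ and by descending induction on $s$, starting from (3). Let $s\in W$ and let $s'$ be slightly larger. A closed point of $\FL^s_{\beta,m}$ is the sum of an $s'$-stable pair complex and a semistable sheaf of slope $s$, possibly zero. So the good moduli space is covered by the images of the proper good moduli spaces of finitely many stacks $\FL^{s'}_{\beta_0,m_0}\times_B\FM_{\beta_1,m_1}$. Being separated, it is proper. For $s''$ slightly smaller than $s$, the stack $\FL^{s''}_{\beta,m}$ is the semistable locus in $\FL^s_{\beta,m}$ for $\Lambda^{-1}$. Its good moduli space is projective over the previous one. This completes the proof of Theorem \ref{thm:stacks}.\qed

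\section{Virtual classes and simple walls}\label{sec:virtual}

We now prove Theorem \ref{thm:simple}. We use two properties of Siebert's class, both valid equivariantly. First, it commutes with smooth pullback, if the relative tangent bundle is added to $\BT$. Second, if $Y$ is the zero scheme of a section $f$ of a vector bundle $\CE$ on a smooth $A$, then $[Y,T_A-\CE]$ is the localized Euler class $e(\CE,f)$ \cite[Sections 6.1 and 14.1]{Fu}. We call $(A,\CE,f)$ a \emph{chart}.

\subsection{Derived structures}
Our stacks have derived enhancements. Before adding flags, the tangent complex over $B$ is $\RHom(\BE,\BE)_0[1]$ for pair type and $\RHom(\BE,\BE)[1]$ for sheaf type \cite{STV}. Both $E$ and $E\otimes K$ lie in $\CA$, so by Serre duality these complexes have Tor-amplitude at most 2.

Consider a family of sheaves $F$ with $\varepsilon=1$ over a derived base. The line bundle $\det F$ is trivialized off the support of $F$. The support has codimension 2 in the fibres, so on the classical truncation this trivialization extends. We can therefore take the logarithm of $\det F$, which is a class in $H^1(\CO)$ with support in that of $F$. Multiply it by $\rho^{-1}$ and integrate along the fibres of $\pi$. The result is a section
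\[\tau\in H^{-2}(\kappa)\]
over the derived stack of sheaves. The differential of the determinant is the trace \cite{STV}. So $d\tau$ is Serre dual to $\rho^{-1}\id_F\colon F\to F\otimes K$, and it is surjective on $\Ext^3(F,F)$.

When $\varepsilon=1$ we replace the derived stack by the derived zero locus of $\tau$. This does not change the truncation or the bound on the amplitude. With this convention the tangent complex of each of our marked stacks has class $\BT+\Omega$, by \eqref{eq:T}.

Let $\CH^2$ be the top cohomology sheaf of the tangent complex. After any classical base change, the functionals on $\CH^2$ are the \emph{Higgs fields} $\phi\colon E\to E\otimes K$. They are required to be trace free for pair type, and are taken modulo $\rho^{-1}\id$ when $\varepsilon=1$. The endomorphism $\rho\phi$ acts on $\Fr(E)$, and so defines a vector in $T_\fl\otimes\kappa^{-1}$. Dually we obtain a map
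\[o\colon\Omega\to\CH^2,\qquad\CC=\coker(o).\]
The functionals on $\CC$ are the Higgs fields for which $\rho\phi$ preserves the marking.

\begin{lemma}\label{lem:higgs}
The sheaf $\CC$ vanishes at semistable points with trivial stabilizer. At a polystable point $E_1\oplus E_2$ on a simple wall, its fibre has dimension equal to the excess. If the excess is $1$, the dual of the fibre is spanned by $\rho^{-1}\id_{E_i}$, for any $i$ with $\varepsilon_i=1$.
\end{lemma}
\begin{proof}
Let $\phi\ne0$ be a Higgs field on an object which is semistable for the slope $s$. Its image $G$ in $\CA$ is a 1-dimensional sheaf; for pair type this is because a trace-free $\phi$ vanishes generically. Now $G$ is a quotient of $E$, and $G\otimes K^{-1}$ is a subobject of $E$. Thus
\[0\le\theta_s(G)=\theta_s(G\otimes K^{-1})-d_{[G]}\le-d_{[G]}.\]
By tameness, $d_{[G]}=0$ and $\rho$ is invertible along $G$. So $\phi\mapsto\rho\phi$ is injective, and the image of $\rho\phi$ is a sheaf with $\varepsilon=1$.

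At a point with trivial stabilizer the endomorphisms preserving the marking are scalars. At $E_1\oplus E_2$ they are spanned by the two projections. The lemma follows.
\end{proof}

\subsection{Charts}\label{subsec:charts}
Let $Y$ be one of our stacks. Let $U$ be an affine scheme, possibly with a $T$-action, and let $U$ or $[U/T]$ map smoothly to $Y$. Since $U$ is affine and $T$ is reductive, the map lifts to the derived enhancement. The resulting derived structure on $U$ has an equivariant presentation
\begin{equation}\label{eq:presentation}
\Sym_{\CO_A}\big(\CE_1^\vee[1]\oplus\CE_2^\vee[2]\big),
\end{equation}
with $A$ affine and smooth over $B$. This is obtained by the usual attachment of cells, which stops at this stage because of the bound on the amplitude; compare \cite[Section 4]{BBJ}. The differential is given by a section $f$ of $\CE_1$ and a map $\sigma\colon\CE_1\to\CE_2$ with $\sigma(f)=0$. We have $U=\{f=0\}$ and $\CH^2=\coker(\sigma)|_U$.

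After replacing $A$ by an \'etale neighbourhood of $U$, the bundle $\Omega$ extends to $A$. The map $o$ lifts to $o\colon\Omega\to\CE_2$ on $A$. Near the points where $\CC=0$, the map $(\sigma,o)$ is surjective. Then
\begin{equation}\label{eq:chart}
\big(A,\ \ker(\CE_1\oplus\Omega\to\CE_2),\ (f,0)\big)
\end{equation}
is a chart for the pullback of $[Y,\BT]$.

By Jouanolou's trick, a basic algebraic space is the base of an affine bundle whose total space is affine. Pullback along this bundle is an isomorphism on Chow groups. By Lemma \ref{lem:higgs}, each of our moduli spaces of stable objects acquires a chart after such a pullback. Taking fibre products of charts gives
\begin{equation}\label{eq:product}
[Y_1\times_BY_2,\ \BT_1+\BT_2-T_B]=\Delta_B^!\big([Y_1,\BT_1]\times[Y_2,\BT_2]\big).
\end{equation}
For a flag bundle, pull back a chart of the base and add the summand $\Omega'$ with the zero section. This proves the formula in Theorem \ref{thm:simple}(1). The constant $c_{S'}$ is the degree of the top Chern class of the cotangent bundle of the flag variety.

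\subsection{The master space}
Let $\FR$ be the stack of semistable objects on a simple wall. Its closed points have stabilizer $1$ or $\BG_m$. The other points have stabilizers which are finite and connected, hence trivial.

Let $a\in S_2$ be the element used to remove the scalars of the second summand, and let $R\to\FR$ be the $T$-torsor of $\xi_a$. The stabilizers act faithfully on $\xi_a$. So $R$ is an algebraic space, affine over the good moduli space of $\FR=[R/T]$. Its fixed locus is
\[Z=\bigsqcup Y_1\times_BY_2,\]
on which the universal objects are given by \eqref{eq:subst}. The action is free away from $Z$. The two moduli spaces $Y^\pm$ are the quotients of $R$ for the two nontrivial linearizations.

Put $\fu=[\FR,\BT]$, regarded as a class in $A^T_*(R)$. It restricts to the classes of $Y^\pm$. By the localization theorem \cite{EG}, $\fu$ becomes the pushforward of a unique $\fu_\loc\in A_*(Z)[z^{\pm1}]$ after inverting $z$.

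Form the master space $(R\times\BP^1)/\!/T$ of \cite{Th}. It is proper over $B$ and has a residual torus action with fixed loci $Y^+$, $Y^-$ and $Z$. The class $\fu\times[\BP^1]$ descends to it, and the pushforward of any polynomial integrand $I$ against this class is polynomial in the equivariant parameter. Localizing and taking the residue gives
\begin{equation}\label{eq:master}
\int_{[Y^+]}I-\int_{[Y^-]}I=\Res_z\int_{\fu_\loc}I|_Z.
\end{equation}
Here integration means pushforward to $\CX^r$, after base change from $B$. Theorem \ref{thm:simple}(2) now follows from \eqref{eq:product} and the next proposition.

\begin{proposition}\label{prop:polar}
On each part $Y_1\times_BY_2$ of $Z$ we have
\[\fu_\loc\equiv\mathsf K\cap[Y_1\times_BY_2,\ \BT_1+\BT_2-T_B]\]
modulo polynomials in $z$.
\end{proposition}

A class supported on $Z$ has polynomial localization. So the left side, modulo polynomials, depends only on the restriction of $\fu$ to $R\setminus Z$, where $\CC=0$. This observation is what allows us to work with $\CC\ne0$ along $Z$.

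Choose an affine bundle $Z'\to Y_1\times_BY_2$ with $Z'$ affine. By \cite[Theorems 1.3 and 1.5]{AHHR}, the smooth map $Z'\times BT\to Z\times BT$ extends to a smooth map $[U/T]\to\FR$, with $U$ an affine $T$-scheme and $U\times_RZ=Z'$. Then $U^T=Z'$, and we may compute $\fu_\loc$ after pulling back to $U$. Choose a presentation \eqref{eq:presentation}. We shrink $A$ around $Z'$ whenever convenient. Write $N_A$ for the normal bundle of $A^T$ in $A$, and $[Z']$ for the pullback of the class on the right side of the proposition.

By \eqref{eq:T}, the moving part of $\BT+\CO$ on $Z$ is $N$. Its fixed part is
\begin{equation}\label{eq:fixedpart}
\BT_1+\BT_2-T_B+(\varepsilon_1+\varepsilon_2-\varepsilon)\kappa.
\end{equation}
Suppose the excess is 0. Then \eqref{eq:chart} is an equivariant chart $(A,\CE,f)$ near $Z'$. Localization on the smooth variety $A$ gives
\[\fu_\loc=\frac{e(\CE^\mov)}{e(N_A)}\cap e(\CE^\fix,f)=\Psi(0)\cap[Z'].\]
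It remains to treat excess 1.

\subsection{Walls of excess one}\label{subsec:blowup}

\begin{lemma}\label{lem:cosection}
Near $Z'$ there are an equivariant vector bundle $\CE$ on $A$, an invariant section $f$ with zero scheme $U$, and an equivariant map $\psi\colon\CE\to\kappa$ with the following properties.
\begin{enumerate}
\item $\psi(f)=0$, and $\psi$ vanishes on $A^T$.
\item $\psi$ is surjective along $U\setminus Z'$, and there $(A,\ker\psi,f)$ is a chart for $\fu$.
\item $e(\CE^\fix,f|_{A^T})=[Z']$ and $N_A-\CE^\mov=N$.
\item For $y\in Z'$ and a nonzero vector $v$ in the moving part of $T_yU$, the derivative $d\psi(v)$ is nonzero on $\CE_y^\mov$.
\end{enumerate}
\end{lemma}
\begin{proof}
The data $(A^T,\CE_1^\fix,\CE_2^\fix)$ present a derived scheme with trivial $T$-action which maps equivariantly to the derived $U$. Over it the universal object splits into two weight spaces. Choose a summand $E_i$ with $\varepsilon_i=1$ and pull back its section $\tau$. It is represented by a cocycle $\se+Q$ of degree $-2$, where
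\[\se\colon\CE_2^\fix\to\kappa,\qquad Q\colon\textstyle\bigwedge^2\CE_1^\fix\to\kappa,\qquad\se\circ\sigma+Q(f,-)=0\ \text{ on }A^T.\]
The fact that $Q$ is alternating will be essential. Along $Z'$ the map $\se$ represents $d\tau$, that is, the Higgs field $\rho^{-1}\id_{E_i}$. Extend $\se$ and $Q$ equivariantly to $\CE_2$ and $\bigwedge^2\CE_1$ on $A$.

The projection onto $E_i$ preserves the marking, so $\se\circ o$ vanishes on the scheme $Z'=U\cap A^T$. Near $Z'$ the map $\se$ is surjective, and we choose an equivariant splitting $\CE_2=\kappa\oplus\ker\se$. After changing $o$ by a map which vanishes on $U$, we may assume that $\se\circ o$ vanishes on $A^T$.

By Lemma \ref{lem:higgs}, the image of $(\sigma,o)$ at a point of $Z'$ is exactly $\ker\se$. So near $Z'$ the composite $\CE_1\oplus\Omega\to\CE_2\to\ker\se$ is surjective. Let $\CE$ be its kernel, with section $(f,0)$, and put
\[\psi=\se\circ(\sigma,o)+Q(f,-).\]
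Then $\psi(f)=Q(f,f)=0$. On $A^T$ the map $\psi$ vanishes on the fixed part of $\CE$ by the cocycle condition, and on the moving part by equivariance. This proves (1). On $U$ the cokernel of $\psi$ is $\CC$, and $\ker\psi$ has the same class in $K$-theory as the bundle in \eqref{eq:chart}. This proves (2). Part (3) follows from \eqref{eq:fixedpart}.

For (4), equivariance shows that $d\psi(v)$ vanishes on $\CE^\fix_y$. Suppose it vanishes altogether. Then $\CC$ is free of rank one on the first order deformation given by $v$. So the Higgs field at $y$ extends to this deformation, compatibly with the marking. Applying $\rho$, we find that the projection onto $E_i$ extends to an endomorphism preserving the marking. Idempotents lift, so the deformation is a direct sum of marked objects. Hence $v$ is tangent to $U\times_RZ=Z'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:polar} for excess one]
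Let $b\colon\widetilde A\to A$ be the blow-up along $A^T$. Let $\Delta=\BP(N_A)$ be the exceptional divisor and $h=c_1(\CO(-\Delta))$. Put
\[\widetilde\CE=\ker\big(b^*\CE\to\CE^\mov|_\Delta\big).\]
The section $f$ lifts to a section $\widetilde f$ of $\widetilde\CE$. Its zeros on $\Delta$ are the pairs $(y,[v])$ with $y\in Z'$ and $v$ in the moving part of $T_yU$. There is an exact sequence
\begin{equation}\label{eq:exc}
0\to\CE^\mov\otimes\CO(-\Delta)|_\Delta\to\widetilde\CE|_\Delta\to\CE^\fix\to0.
\end{equation}

Write $\psi$ in a local homogeneous frame. By Lemma \ref{lem:cosection}(1), all its components lie in the ideal of $A^T$. The components along the fixed part are invariant functions, so they lie in the square of this ideal. Hence $\psi$ induces a map
\[\widetilde\psi\colon\widetilde\CE\to\kappa(-2\Delta),\qquad\widetilde\psi(\widetilde f)=0.\]
At $(y,[v])$ its restriction to the subbundle in \eqref{eq:exc} is $d\psi(v)$. By parts (2) and (4) of the lemma, $\widetilde\psi$ is surjective along the whole zero locus of $\widetilde f$. So we may define
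\[\widetilde\fu=e(\ker\widetilde\psi,\widetilde f).\]
The class $b_*\widetilde\fu$ agrees with $\fu$ on $U\setminus Z'$. It is therefore enough to localize $b_*\widetilde\fu$.

We have $(\lambda+2h)\cap\widetilde\fu=e(\widetilde\CE,\widetilde f)$. Intersect with $\Delta$, use \eqref{eq:exc} and part (3) of the lemma, and push forward to $b^{-1}(U)$. This gives
\[-h(\lambda+2h)\cap\widetilde\fu=e\big(\CE^\mov\otimes\CO(-\Delta)\big)\cap b^*[Z'],\]
where $b^*[Z']$ is the flat pullback to $\Delta|_{Z'}$. All fixed points of $\widetilde A$ lie on $\Delta$, and $\CO(-\Delta)$ has nonzero weight at each of them. So $h$ and $\lambda+2h$ act invertibly once $z$ is inverted. This is the step at which we divide by the Hodge class.

Now use the residue formula for pushforward along $\BP(N_A)$, together with $N=N_A-\CE^\mov$. Summing over the weights $w$ of $N_A$, and treating $\Psi$ as a rational function, we obtain
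\[(b_*\widetilde\fu)_\loc=\sum_{w}\Res_{h=-wz}\frac{\Psi(h)\,dh}{-h(\lambda+2h)}\cap[Z'].\]
The remaining poles of this differential lie at $h=\infty$ and at $h=0,-\lambda/2$. The residue at infinity is polynomial in $z$. The other two residues add up to $-(\Psi(0)-\Psi(-\lambda/2))/\lambda$. Since the sum of all residues is zero, we get $(b_*\widetilde\fu)_\loc\equiv\mathsf K\cap[Z']$.
\end{proof}

This completes the proof of Theorem \ref{thm:simple}, and hence of Theorem \ref{thm:wc}.

\section{Proof of Theorem \ref{thm:main}}

Fix $\bk$, and let $Z^\vee_\beta(q|\bk)$ be the series \eqref{eq:Z} formed with $\PT^\vee$ in place of $\PT$. It is a Laurent series in $q^{-1}$, up to the factor $q^{d_\beta/2}$. The isomorphism $\delta$ of Theorem \ref{thm:stacks}(4) preserves $\BT$ and multiplies $\ch_k(\BE)$ by $(-1)^k$. Hence, as formal series,
\begin{equation}\label{eq:dual}
Z^\vee_\beta(q|\bk)=(-1)^{k_1+\ldots+k_r}Z_\beta(q^{-1}|\bk).
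\end{equation}

Multiply the two formulas of Theorem \ref{thm:wc} by $q^m$ and sum over $m$. Group the terms according to the following data: the number $k$, the classes $\beta_j$, the sets $S_j$, the value of $m_0$, and the residue of $m_j$ modulo $\ell_j=H\cdot\beta_j$ for $j\ge1$. Only finitely many groups are nonzero.

Within one group write $m_j=\bar m_j+t_j\ell_j$, so that $\nu_j=\bar\nu_j+(t_j,0)$. Put $\nu_0=x_0$ and $t_0=0$. We never have $\nu_j=\nu_{j-1}$. For $j=1$ this is because $s_0$ is irrational, and for $j>1$ it is because $S_j$ and $S_{j-1}$ are disjoint and the weights are generic. So there are integers $c_j$ such that
\[\nu_j>\nu_{j-1}\iff t_j-t_{j-1}\ge c_j,\qquad\nu_j<\nu_{j-1}\iff t_j-t_{j-1}<c_j.\]
By Lemma \ref{lem:bilinear} and Proposition \ref{prop:periodic}, the relevant moment of the iterated bracket, multiplied by $q^m$, equals
\[q^{m_0+\sum\bar m_j}\,P(t)\,(-q)^{\sum\ell_jt_j}\]
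for a polynomial $P\colon\BZ^k\to A^*(\CX^r)$. The same $P$ occurs in both formulas.

By Lemma \ref{lem:cones}, the contributions of this group to $Z_\beta$ and to $Z_\beta^\vee$ are the expansions at $0$ and at $\infty$ of one rational function. Its poles away from $0$ and $\infty$ satisfy $(-q)^{H\cdot(\beta_j+\ldots+\beta_k)}=1$ for some $j$. Summing over the groups, we see that $Z_\beta$ and $Z_\beta^\vee$ expand the same element of $A^*(\CX^r)\otimes q^{d_\beta/2}\BQ(q)$. Equation \eqref{eq:dual} is then the functional equation.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Parts (1) and (2) follow from the examples of tame classes given after Theorem \ref{thm:main}. For (3), the series \eqref{eq:Z} lies in a single codimension. It can therefore be computed on a finite approximation $X\times^GU\to U/G$ of the Borel construction \cite{EG}, with $U/G$ smooth and quasi-projective. The proof of Theorem \ref{thm:main} uses only that curve classes are additive, are locally constant in families, and determine the degrees of line bundles. Since $G$ acts trivially on $H_2(X,\BZ)$, we may use classes in this group. The class $\beta$ is then tame in the approximating family, and the theorem applies.
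\end{proof}

\begin{thebibliography}{AHHR}
\bibitem[Al]{Al} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).
\bibitem[AHHR]{AHHR} J. Alper, J. Hall, D. Halpern-Leistner and D. Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, arXiv:2205.08623.
\bibitem[AHR]{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[AJ]{AJ} R. Anderson and D. Joyce, \emph{The Pandharipande--Thomas rationality conjecture for superpositive curve classes on projective complex 3-manifolds}, arXiv:2604.05664.
\bibitem[BBJ]{BBJ} C. Brav, V. Bussi and D. Joyce, \emph{A Darboux theorem for derived schemes with shifted symplectic structure}, J. Amer. Math. Soc. 32 (2019).
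\bibitem[Br]{Br} T. Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011).
\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998); \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem[HT]{HT} D. Huybrechts and R. P. Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).
\bibitem[Jo]{Jo} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.
\bibitem[KM]{KM} I. Karpov and M. Moreira, \emph{Rationality and symmetry of stable pairs generating series of Fano 3-folds}, arXiv preprint, April 2026.
\bibitem[KL]{KL} Y.-H. Kiem and J. Li, \emph{A wall crossing formula of Donaldson--Thomas invariants without Chern--Simons functionals}, arXiv:0905.4770.
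\bibitem[KLS]{KLS} Y.-H. Kiem, J. Li and M. Savvas, \emph{Generalized Donaldson--Thomas invariants via Kirwan blowups}, arXiv:1712.02544.
\bibitem[KLT]{KLT} N. Kuhn, H. Liu and F. Thimm, \emph{Wall-crossing for invariants of equivariant 3CY categories}, arXiv:2512.23012.
\bibitem[Li]{Li} M. Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. 15 (2006).
\bibitem[MS]{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem[Mo]{Mo} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem[Pa1]{Pa1} R. Pandharipande, \emph{Descendents for stable pairs on 3-folds}, arXiv:1703.01747.
\bibitem[Pa2]{Pa2} R. Pandharipande, \emph{Moduli of curves and moduli of sheaves}, arXiv:2501.15607.
\bibitem[PP1]{PP1} R. Pandharipande and A. Pixton, \emph{Descendent theory for stable pairs on toric 3-folds}, arXiv:1011.4054.
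\bibitem[PP2]{PP2} R. Pandharipande and A. Pixton, \emph{Gromov--Witten/Pairs correspondence for the quintic 3-fold}, arXiv:1206.5490.
\bibitem[PT]{PT} R. Pandharipande and R. P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).
\bibitem[Par]{Par} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en and G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
\bibitem[Si]{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg, 2004.
\bibitem[Sim]{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
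\bibitem[St]{St} R. Stanley, \emph{Combinatorial reciprocity theorems}, Adv. Math. 14 (1974).
\bibitem[Th]{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).
\bibitem[To]{To} Y. Toda, \emph{Generating functions of stable pair invariants via wall-crossings in derived categories}, Adv. Stud. Pure Math. 59 (2010).
\end{thebibliography}

\end{document}
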